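\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\s}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Optimal bump conditions]{Optimal bump conditions for Calder\'on-Zygmund operators on spaces of homogeneous type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
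We determine which systems of Orlicz bump conditions imply weighted norm inequalities for Calder\'on-Zygmund operators on spaces of homogeneous type. For linear operators we treat the Lorentz scale $L^{p,r}(\s)\to L^{p,s}(u)$, $1\le r\le p\le s\le\infty$. The weak and strong separated bump theorems are two points of this scale, and bumps below the $B_p$ threshold give sharp inequalities at other points. For $m$-linear operators we characterize the strong type inequality for all $1<p_1,\dots,p_m<\infty$, and the weak type inequality when the target exponent exceeds one. In each case we bound the best constant by an explicit series, and we show that on the real line the bound is attained up to a constant factor.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $T$ be a Calder\'on-Zygmund operator and $1<p<\infty$. The two-weight $A_p$ condition on a pair $(u,\s)$ is too weak to give
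\begin{equation}\label{eq:intro}
\|T(f\s)\|_{L^p(u)}\le C\|f\|_{L^p(\s)}.
\end{equation}
The bump conditions of P\'erez~\cite{P} strengthen it by replacing averages with Orlicz norms. Lerner~\cite{L13}, and for $p=2$ Nazarov, Reznikov, Treil and Volberg~\cite{NRTV}, proved~\eqref{eq:intro} when both weights are bumped in one supremum by Young functions with $\bar A\in B_{p'}$ and $\bar B\in B_p$. Cruz-Uribe, Reznikov and Volberg~\cite{CRV} conjectured that the separated conditions
\begin{equation}\label{eq:sep}
\sup_Q\|u^{1/p}\|_{A,Q}\|\s^{1/p'}\|_{p',Q}<\infty,\qquad
\sup_Q\|u^{1/p}\|_{p,Q}\|\s^{1/p'}\|_{B,Q}<\infty
\end{equation}
are enough, and verified this for $A(t)=t^p\log(e+t)^{p-1+\delta}$ and $B(t)=t^{p'}\log(e+t)^{p'-1+\delta}$, $\delta>0$. Anderson, Cruz-Uribe and Moen~\cite{ACM} carried this theorem over to spaces of homogeneous type, together with the weak $(p,p)$ inequality under the first condition alone.

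Wider classes of bumps were treated by Lacey~\cite{La}, Treil and Volberg~\cite{TV} and Li~\cite{Li}; see the survey in~\cite{L22}. Recently Zhou~\cite{Z} proved the conjecture for $p=2$, and the last section of that paper discusses other exponents. For multilinear operators the closest results known to us are the mixed $A_p$-$A_\infty$ estimates in~\cite{DHL,LS,ZK}.

These bump theorems each show that a given pattern of conditions is sufficient. Here we start from an arbitrary collection of conditions, each bumping any subset of the weights, and compute the best constant in the resulting inequality. We do this for linear operators between Lorentz spaces, where no $B_p$ hypothesis is needed, and for multilinear operators between Lebesgue spaces.

\medskip

We first fix our terminology. A space of homogeneous type (SHT) is a triple $(X,\rho,\mu)$, with $\rho$ a quasimetric and $\mu$ a doubling Borel measure that is positive and finite on balls. As usual the Lebesgue differentiation theorem is taken to hold (cf.~\cite[Section~2]{ACM}). Weights are non-negative and integrable on balls. We write $\s(E)=\int_E\s\,d\mu$, $\av{\s}_E=\s(E)/\mu(E)$ and $a\wedge b=\min(a,b)$.

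An $m$-linear Calder\'on-Zygmund kernel satisfies
\[
|\mathcal K(y_0,\dots,y_m)|\le C\mu(B(y_0,d))^{-m},\qquad d=\max_i\rho(y_0,y_i)>0,
\]
and changes by at most $C(\rho(y_i,y_i')/d)^\eta\mu(B(y_0,d))^{-m}$ when one variable $y_i$ is moved to a point $y_i'$ with $\rho(y_i,y_i')\le cd$. An $m$-linear Calder\'on-Zygmund operator is given by such a kernel off the common support of its arguments, and is bounded from $L^{q_1}\times\dots\times L^{q_m}$ to $L^q$ for some $1<q_i<\infty$ with $1/q=\sum1/q_i$. We include in the definition the standard endpoint bound $L^1\times\dots\times L^1\to L^{1/m,\infty}$. When $m=1$ these are the operators of~\cite{ACM}.

By a Young function we mean a convex increasing bijection $\Phi$ of $[0,\infty)$. We allow $\Phi(t)=t$, which means no bump. Put
\[
\|\s\|_{\Phi,E}=\inf\{\lambda>0:\av{\Phi(\s/\lambda)}_E\le1\},\qquad
e_\Phi(k)=2^{-k}\Phi^{-1}(2^k)
\]
for $k\in\N=\{1,2,\dots\}$. The sequence $e_\Phi$ is non-increasing. For the log bump $\Phi(t)=t\log(e+t)^\lambda$, $\lambda\ge0$, we have $e_\Phi(k)\approx k^{-\lambda}$. As in~\cite{NRTV,TV,Z}, we apply $\Phi$ to the weight itself. To compare with~\eqref{eq:sep}, let $A(t)=\Phi(t^p)$. Then $\|u^{1/p}\|_{A,E}=\|u\|_{\Phi,E}^{1/p}$, and $\bar A\in B_{p'}$ exactly when $e_\Phi^{1/p}\in\ell^{p'}$, because $A^{-1}(t)\bar A^{-1}(t)\approx t$.

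Fix $1<p_1,\dots,p_m<\infty$ and let $1/p=\sum1/p_i$. Set $\beta_i=1/p_i$ for $i\ge1$ and $\beta_0=1-1/p$, so that $\sum_{i=0}^m\beta_i=1$. The weights are $\s_0=u,\s_1,\dots,\s_m$. A \emph{system} is any non-empty set $\A$ of tuples $\vec\Phi=(\Phi_0,\dots,\Phi_m)$ of Young functions. Its bump constant and its \emph{profile} are
\[
[\vec\s]_\A=\sup_{\vec\Phi\in\A}\sup_B\prod_{i=0}^m\|\s_i\|_{\Phi_i,B}^{1-\beta_i},
\qquad
\Theta(k_0,\dots,k_m)=\inf_{\vec\Phi\in\A}\prod_{i=0}^me_{\Phi_i}(k_i)^{1-\beta_i},
\]
where $B$ runs over all balls. The profile is non-increasing in each variable. For $m=1$, the system $\{(\Phi,\Psi)\}$ is a double bump condition, and $\{(\Phi,t),(t,\Psi)\}$ is a pair of separated conditions. All norm inequalities below are stated for bounded functions of bounded support, with the constants on the right assumed finite.

\medskip

Our first theorem concerns linear operators.

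\begin{theorem}\label{thm:lorentz}
Let $T$ be a linear Calder\'on-Zygmund operator on an SHT, $1<p<\infty$ and $1\le r\le p\le s\le\infty$. Given a system $\A$, put
\[
N^{r,s}(\A)=\|\Theta(\cdot,1)\|_{\ell^{r'}(\N)}+\|\Theta(1,\cdot)\|_{\ell^s(\N)}.
\]
Then for every pair of weights,
\[
\|T(f\s)\|_{L^{p,s}(u)}\le C(T,X,p,r,s)\,N^{r,s}(\A)\,[u,\s]_\A\,\|f\|_{L^{p,r}(\s)}.
\]
\end{theorem}

For example, suppose~\eqref{eq:sep} holds with $A(t)=t^p\log(e+t)^{\lambda_0}$ and $B(t)=t^{p'}\log(e+t)^{\lambda_1}$. Then $T(\cdot\,\s)$ maps $L^{p,r}(\s)$ to $L^{p,s}(u)$ provided
\[
\lambda_0>p/r'\quad\text{and}\quad\lambda_1>p'/s.
\]
We may take $\lambda_0=0$ if $r=1$, and $\lambda_1=0$ if $s=\infty$. The two separated bump theorems of~\cite{ACM} are the cases $(r,s)=(p,\infty)$ and $(p,p)$ of this example. For general $\Phi$ and $\Psi$, the case $r=s=p$ is the separated bump conjecture in the form studied in~\cite{Z}.

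The multilinear answer involves more series. Let $\DD=\{1,2,4,\dots\}$. For $j\in\{0,\dots,m\}$, a non-empty set $I\subset\{0,\dots,m\}\setminus\{j\}$ and $k\in\DD$, define
\begin{equation}\label{eq:theta}
\theta_{I,j}(k)=\max\ \Theta(k_0,\dots,k_m)\prod_{i\ne j}k_i^{\beta_i}.
\end{equation}
The maximum is over all $k_0,\dots,k_m\in\DD\cap[1,k]$ with $k_j=1$ and $k_i=k$ for $i\in I$. With $\beta_I=\sum_{i\in I}\beta_i$, let
\[
N_{I,j}=\Big(\sum_{k\in\DD}\theta_{I,j}(k)^{1/\beta_I}\Big)^{\beta_I}.
\]
If $p\le1$ we use these quantities only for $j=0$.

\begin{theorem}\label{thm:strong}
Let $T$ be an $m$-linear Calder\'on-Zygmund operator on an SHT and let $\A$ be a system. Put $N(\A)=\max_{I,j}N_{I,j}$ if $p>1$, and $N(\A)=\max_IN_{I,0}$ if $p\le1$. Then
\[
\|T(f_1\s_1,\dots,f_m\s_m)\|_{L^p(u)}\le C(T,X,\vec p\,)\,N(\A)\,[\vec\s]_\A\prod_{i=1}^m\|f_i\|_{L^{p_i}(\s_i)}.
\]
\end{theorem}

\begin{theorem}\label{thm:weak}
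In the same setting let $p>1$, and put $W(\A)=\max\{N_{I,j}:0\in I\}$. Then
\[
\|T(f_1\s_1,\dots,f_m\s_m)\|_{L^{p,\infty}(u)}\le C(T,X,\vec p\,)\,W(\A)\,[\vec\s]_\A\prod_{i=1}^m\|f_i\|_{L^{p_i}(\s_i)}.
\]
\end{theorem}

All three results are optimal for every system.

\begin{theorem}\label{thm:converse}
Let $X=\R$ and let $T$ be the $m$-linear Riesz transform (the Hilbert transform if $m=1$). Fix a system $\A$. If the inequality in Theorem~\ref{thm:lorentz}, \ref{thm:strong} or~\ref{thm:weak} holds for all weights with a constant $C_0$ in front of the bump constant, then $C_0$ is at least $c\,N^{r,s}(\A)$, $c\,N(\A)$ or $c\,W(\A)$, respectively. Here $c>0$ depends only on the exponents.

If $\A$ is finite and the relevant quantity is infinite, then the operator is unbounded for a single tuple of weights with $[\vec\s]_\A<\infty$.
\end{theorem}

For log bumps the criterion becomes geometric. We write $p_0=p'$ when $p>1$.

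\begin{corollary}\label{cor:log}
Let $\Lambda\subset[0,\infty)^{m+1}$ be finite and non-empty, and let $\A$ consist of the tuples $\Phi_i(t)=t\log(e+t)^{\lambda_i}$, $\lambda\in\Lambda$. Then $N(\A)<\infty$ if and only if, for each $j$ (only $j=0$ when $p\le1$), the convex hull of $\Lambda$ contains a point with $\lambda_i>p_i'-1$ for all $i\ne j$.
\end{corollary}

Beyond log bumps, the finiteness of $N(\A)$ does not reduce to a $B_p$ condition for each weight. We give an example in Remark~\ref{rem:example}.

\medskip

The paper is arranged in the following way. Section~\ref{sec:sparse} reduces matters to sparse operators. In Section~\ref{sec:life} we assign to each weight and cube a \emph{lifetime}, which is roughly the number of sparse generations that the mass of the weight survives. Lifetimes give lower bounds for all Orlicz norms at once, and they seldom cross any given level. Section~\ref{sec:embed} contains the main step, a multilinear embedding theorem. We deduce Theorems~\ref{thm:strong} and~\ref{thm:weak} in Section~\ref{sec:multi}, and Theorem~\ref{thm:lorentz} in Section~\ref{sec:lorentz}. The examples are in Section~\ref{sec:examples}.

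Several of our tools are borrowed. We use parallel stopping cubes as in~\cite{H,La} and, in the multilinear case, \cite{DHL,ZK}. We sort cubes by their local $A_p$ product as in~\cite{HL}, and pass from testing to weak type as in~\cite{LSU}. Lemma~\ref{lem:life}(c) is a form of the classical upcrossing inequality. Jumps of a supermartingale, namely the local entropy, are also estimated in Zhou's proof~\cite{Z}.

Two questions are not addressed here. We do not characterize the weak type inequality when $p\le1$. Also, since $\Phi$ is convex, we do not cover those functions $A$ in~\eqref{eq:sep} for which $A(t)/t^p$ is not comparable to an increasing function, and likewise for $B$.

\section{Sparse operators and Carleson families}\label{sec:sparse}

From now on, implicit constants depend only on $T$, $X$ and the exponents. The only fact about $T$ that we need for the upper bounds is sparse domination, which originates in~\cite{L13}. The following version is \cite[Theorems~1.5 and~2.5]{CIRXY}. The balls in it may be those of an equivalent quasimetric.

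\begin{theorem}\label{thm:dom}
Given $g_1,\dots,g_m\in L^1(\mu)$ and a ball $B_0$, there are two families of balls $S_1,S_2$ such that
\[
|T(g_1,\dots,g_m)|\le C(T,X)\sum_{\nu=1}^2\sum_{B\in S_\nu}\prod_{i=1}^m\av{|g_i|}_B\,\chi_B\quad\text{a.e. on }B_0.
\]
In each family there are pairwise disjoint sets $E_B\subset B$ with $\mu(E_B)\ge c(X)\mu(B)$.
\end{theorem}

By \cite[Theorem~4.1]{HK}, there are finitely many dyadic grids such that each ball lies in a cube of comparable measure from one of them. Replace each ball by such a cube. Because the sets $E_B$ are disjoint, each cube occurs boundedly often, and the cubes obtained in one grid satisfy $\sum_{Q\subset R}\mu(Q)\le C\mu(R)$. By monotone convergence we may keep only finitely many of them.

In a finite family $S$ of distinct cubes from one grid, the \emph{children} of $Q$ are the maximal cubes of $S$ strictly inside $Q$. Parents and generations always refer to this relation. Let $\Omega_k(Q)$ be the union of the $k$-th generation descendants of $Q$. The last inequality gives $\mu(\Omega_k(Q))\le C\mu(Q)/k$. After splitting the family by generation modulo a large integer, we may therefore assume
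\begin{equation}\label{eq:sparse}
\mu(\Omega_k(Q))\le2^{-k}\mu(Q),\qquad Q\in S,\ k\ge1.
\end{equation}
This property passes to subfamilies. It thus suffices to prove Theorems~\ref{thm:lorentz}--\ref{thm:weak} for non-negative functions and for the operators
\[
T^S(g_1,\dots,g_m)=\sum_{Q\in S}\prod_{i=1}^m\av{g_i}_Q\,\chi_Q,
\]
uniformly over finite families $S$ satisfying~\eqref{eq:sparse}. We discard the cubes on which some weight has zero integral. Each cube $Q$ lies in a ball $B$ of comparable measure, and by convexity
\begin{equation}\label{eq:cubeball}
\|\s\|_{\Phi,Q}\le\frac{\mu(B)}{\mu(Q)}\|\s\|_{\Phi,B}\quad\text{for every }\Phi.
\end{equation}

Call $H:S\to(0,\infty)$ \emph{superadditive} if $\sum H(P)\le H(Q)$ whenever the cubes $P\subset Q$ are pairwise disjoint. Measures are superadditive, and by H\"older's inequality so are weighted geometric means of superadditive functions. A family $\GG\subset S$ is \emph{$(H,L)$-Carleson} if
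\[
\sum_{Q\in\GG,\ Q\subset R}H(Q)\le LH(R)\quad\text{for all }R\in S.
\]
For instance, $S$ is $(\mu,2)$-Carleson.

\begin{lemma}\label{lem:transfer}
Let $H,H'$ be superadditive, $0<\gamma\le1$ and $L\ge1$. Every $(H,L)$-Carleson family $\GG$ is $(H^\gamma H'^{\,1-\gamma},C_\gamma L)$-Carleson.
\end{lemma}

\begin{proof}
Fix $R$, and let $h_t$ be the sum of $H$ over the $t$-th generation of the family $\{Q\in\GG:Q\subset R\}$, $t\ge0$. The sequence $h_t$ is non-increasing, $h_0\le H(R)$, and $\sum_{t'\ge t}h_{t'}\le Lh_t$. Hence $h_{t+\lceil2L\rceil}\le h_t/2$. By H\"older's inequality in each generation, the sum to be estimated is at most $\sum_th_t^\gamma H'(R)^{1-\gamma}\le C_\gamma LH(R)^\gamma H'(R)^{1-\gamma}$.
\end{proof}

We denote the local $A_p$ product by
\[
a_Q=\prod_{i=0}^m\av{\s_i}_Q^{1-\beta_i}.
\]

\begin{lemma}\label{lem:Ap}
Let $p>1$, $H(Q)=\prod_{i=0}^m\s_i(Q)^{\beta_i}$ and $\alpha>0$. The family $\{Q:\alpha/2<a_Q\le\alpha\}$ is $(H,C)$-Carleson. Consequently, for $R\in S$,
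\[
\sum_{Q\subset R,\ a_Q\le\alpha}a_QH(Q)\lesssim\alpha H(R).
\]
\end{lemma}

\begin{proof}
For a small $\eta>0$, the function
\[
\widetilde H(Q)=a_Q^{-\eta}H(Q)=\mu(Q)^{m\eta}\prod_{i=0}^m\s_i(Q)^{\beta_i-\eta(1-\beta_i)}
\]
is a geometric mean with positive exponents. By Lemma~\ref{lem:transfer}, $S$ is $(\widetilde H,C)$-Carleson. On the given family $H\approx\alpha^\eta\widetilde H$, so the sum of $H$ over its cubes inside any one of its members $P$ is at most $CH(P)$. Now sum over the maximal members inside $R$. The second assertion follows by applying the first to $2^{-b}\alpha$, $b\ge0$.
\end{proof}

\section{The lifetime of a weight}\label{sec:life}

Fix a weight $\s$ and put $V_k(Q)=\s(\Omega_k(Q))/\s(Q)$. For $k\in\DD$, $k\ge2$, we define the \emph{$k$-long} cubes recursively, starting from the maximal cubes of $S$. A cube $Q$ is $k$-long if either
\begin{itemize}
\item $V_k(Q)\ge2/3$, or
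\item $V_k(Q)>1/3$ and $Q$ has a $k$-long parent.
\end{itemize}
Since $V_{2k}\le V_k$, induction shows that $2k$-long cubes are $k$-long. The \emph{lifetime} $K(Q)\in\DD$ is the largest $k$ for which $Q$ is $k$-long, and $K(Q)=1$ if there is none.

For $k\in\DD$, let $\GG(k)$ be the family of cubes $Q$ that have a parent $\widehat Q$ such that exactly one of $K(Q)$, $K(\widehat Q)$ is at least $k$. These are the cubes where the lifetime crosses the level $k$. The gap between $1/3$ and $2/3$ makes this family small.

\begin{lemma}\label{lem:life}
Let $k\in\DD$.
\begin{enumerate}
\item[(a)] $\av{\s}_Q\le3e_\Phi(K(Q))\|\s\|_{\Phi,Q}$ for every Young function $\Phi$.
\item[(b)] The family $\{Q:K(Q)\le k\}$ is $(\s,6k)$-Carleson.
\item[(c)] The family $\GG(k)$ is $(\s,4)$-Carleson.
\item[(d)] If $H$ is superadditive, $F\in S$ and $\lambda>0$, then
\[
\sum\big\{H(Q):Q\subset F,\ \s(Q)>\lambda K(Q)H(Q)\big\}\le6\s(F)/\lambda.
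\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $E\subset Q$ and $t=\mu(Q)/\mu(E)$, Jensen's inequality gives
\[
\s(E)/\mu(Q)\le t^{-1}\Phi^{-1}(t)\|\s\|_{\Phi,Q}.
\]
If $K(Q)\ge2$, take $E=\Omega_{K(Q)}(Q)$. Then $\s(E)>\s(Q)/3$ and $t\ge2^{K(Q)}$, and $t^{-1}\Phi^{-1}(t)$ is non-increasing. If $K(Q)=1$, take $E=Q$ and use $\Phi^{-1}(1)\le2e_\Phi(1)$.

(b) Put $E(Q)=Q\setminus\Omega_{2K(Q)}(Q)$. As $Q$ is not $2K(Q)$-long, $\s(Q)\le3\s(E(Q))$. If $K(Q)\le k$ and $x\in E(Q)$, then $Q$ is among the $2k$ smallest cubes of $S$ containing $x$. So these sets $E(Q)$ have overlap at most $2k$.

(c) The family $\GG(1)$ is empty, so let $k\ge2$. Along any chain, the cubes of $\GG(k)$ are alternately $k$-long and not $k$-long. Those of the first kind have $V_k\ge2/3$, and those of the second kind have $V_k\le1/3$. Let $Q$ be of the second kind, and let $P$ run over the maximal cubes of $\GG(k)$ strictly inside $Q$. Then
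\[
\sum_P\s(P)\le\tfrac32\sum_P\s(\Omega_k(P))\le\tfrac32\s(\Omega_k(Q))\le\tfrac12\s(Q).
\]
Hence the mass drops by at least one half in every two generations of $\GG(k)$.

(d) Select a maximal cube $P$ from the family in question. Remove it, together with its descendants of generation less than $2K(P)$, and repeat with the remaining cubes. The sum of $H$ over the cubes removed with $P$ is at most
\[
2K(P)H(P)\le2\s(P)/\lambda\le6\s(E(P))/\lambda.
\]
A cube selected after $P$ is disjoint from $P$ or lies in $\Omega_{2K(P)}(P)$. So the sets $E(P)$ are disjoint subsets of $F$.
\end{proof}

We write $K_i$ and $\GG_i(k)$ for these objects when $\s=\s_i$. By (a) and~\eqref{eq:cubeball}, $a_Q\lesssim[\vec\s]_\A\Theta(K_0(Q),\dots,K_m(Q))$. Our theorems are unchanged when $u$ is multiplied by a constant. We may therefore assume that $[\vec\s]_\A\approx1$ and
\begin{equation}\label{eq:aTheta}
a_Q\le\Theta(K_0(Q),\dots,K_m(Q)),\qquad Q\in S.
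\end{equation}
The upper bounds use the bump conditions only through this inequality.

\section{A multilinear embedding theorem}\label{sec:embed}

In this section we consider any $n\ge1$ weights $\s_1,\dots,\s_n$ and exponents $\gamma_i>0$ with $\sum\gamma_i=1$. For each $i$ we are given a family $\FF_i\subset S$ containing the maximal cubes of $S$. Let $\pi_iQ$ be the smallest cube of $\FF_i$ containing $Q$. We are also given functions
\begin{equation}\label{eq:data}
x_i(Q)=c_i(\pi_iQ)\,\s_i(Q),\qquad c_i>0,\qquad\sum_{F\in\FF_i}x_i(F)\le1.
\end{equation}
We work on the family
\[
S^*=\{Q\in S:\pi_1Q\subset\pi_2Q\subset\dots\subset\pi_nQ\}.
\]
The $n!$ families obtained by reordering the indices cover $S$.

An \emph{$l$-block} is a set $\{Q\in S^*:\pi_lQ=F\}$. On it $\pi_iQ=\pi_iF$ for all $i\ge l$, so it is contained in a single $i$-block. If $Q\in S^*$, then every cube of $S$ between $Q$ and $\pi_1Q$ belongs to the $1$-block of $Q$. Put
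\[
\Gamma_l=\sum_{i\ge l}\gamma_i,\qquad
H_l(Q)=\prod_{i\ge l}\s_i(Q)^{\gamma_i/\Gamma_l},\qquad
Z_l(Q)=\prod_{i\ge l}x_i(Q)^{\gamma_i/\Gamma_l}.
\]
On each $l$-block, $Z_l$ is a constant multiple of the superadditive function $H_l$. For $\CC\subset S^*$, let $\mm_i(\CC)\le1$ be the sum of $x_i(F)$ over the distinct cubes $F=\pi_iQ$, $Q\in\CC$.

\begin{lemma}\label{lem:level}
Let $1\le l\le n$, $k\in\DD$ and $L\ge1$, and let $\CC\subset S^*$ be $(H_l,Ck)$-Carleson. Suppose that for each $i>l$ there is an $(H_i,L)$-Carleson family which contains, for every $Q\in\CC$, a cube $G_i(Q)$ with $Q\subset G_i(Q)\subset\pi_{i-1}Q$. Then
\[
\sum_{Q\in\CC}k^{-\Gamma_l}\prod_{i<l}(K_i(Q)\wedge k)^{-\gamma_i}\,Z_1(Q)\lesssim L^n\prod_{i=1}^n\mm_i(\CC)^{\gamma_i}.
\]
\end{lemma}

\begin{proof}
Write $\mm_i=\mm_i(\CC)$. Let $\CC_i$ consist of the maximal cubes of $\CC$ in each $i$-block, and put $Y_i=\sum_{P\in\CC_i}Z_i(P)$. By disjointness, $\sum_{P\in\CC_i}x_i(P)\le\mm_i$. In particular $Y_n\le\mm_n$.

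We claim that $\CC_{i-1}$ is $(H_i,2L)$-Carleson for $i>l$. Fix $R$ and consider the cubes $P\in\CC_{i-1}$ inside $R$. Those with a common $G_i(P)$ lie in one $(i-1)$-block and so are disjoint. Hence the cubes with $G_i(P)\subset R$ contribute at most $LH_i(R)$. The others have $\pi_{i-1}P=\pi_{i-1}R$, so they are disjoint and contribute at most $H_i(R)$. This proves the claim.

Each cube of $\CC_{i-1}$ lies in a cube of $\CC_i$ from the same $i$-block. The claim therefore gives $\sum_{P\in\CC_{i-1}}Z_i(P)\le2LY_i$, and by H\"older's inequality
\[
Y_{i-1}^{\Gamma_{i-1}}\le\mm_{i-1}^{\gamma_{i-1}}(2LY_i)^{\Gamma_i}.
\]
Define a measure on the finite set $\CC$ by $\omega(\{Q\})=Z_l(Q)$. The Carleson property of $\CC$ gives $\omega(\CC)\lesssim kY_l$. Iterating the last display, we obtain
\begin{equation}\label{eq:omega}
\omega(\CC)^{\Gamma_l}\lesssim k^{\Gamma_l}L^n\prod_{i\ge l}\mm_i^{\gamma_i}.
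\end{equation}
If $l=1$, this is the assertion.

If $l>1$, put $g_i=x_i/((K_i\wedge k)Z_l)$ for $i<l$. We show that
\begin{equation}\label{eq:weakg}
\omega(\{g_i>\lambda\})\lesssim\mm_i/\lambda.
\end{equation}
Fix the $i$-block with $\pi_iQ=F$. On it, $x_i$ and $Z_l$ are constant multiples of $\s_i$ and $H_l$. By Lemma~\ref{lem:life}(d), its cubes with $g_i>\lambda$ and $K_i\le k$ have $\omega$-measure at most $6x_i(F)/\lambda$. Let $P$ run over the maximal cubes of $\CC$ in the block with $g_i>\lambda$ and $K_i>k$. The cubes of this second kind have $\omega$-measure at most
\[
Ck\sum_PZ_l(P)\le\frac C\lambda\sum_Px_i(P)\le\frac C\lambda x_i(F).
\]
Summing over the blocks gives~\eqref{eq:weakg}.

Let $q=1-\Gamma_l\in(0,1)$. By~\eqref{eq:weakg} and Kolmogorov's inequality, $\int g_i^q\,d\omega\lesssim\omega(\CC)^{\Gamma_l}\mm_i^q$. So by H\"older's inequality the sum in the statement is
\[
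k^{-\Gamma_l}\int\prod_{i<l}g_i^{\gamma_i}\,d\omega\lesssim k^{-\Gamma_l}\omega(\CC)^{\Gamma_l}\prod_{i<l}\mm_i^{\gamma_i},
\]
and~\eqref{eq:omega} finishes the proof.
\end{proof}

Taking $l=k=1$ and $G_i(Q)=Q$, and using Lemma~\ref{lem:transfer}, we get the special case
\begin{equation}\label{eq:outer}
\sum_{Q\in\CC}Z_1(Q)\lesssim1\quad\text{if $\CC\subset S^*$ is $(\s_n,C)$-Carleson.}
\end{equation}

\begin{theorem}\label{thm:embed}
Let $M_l(Q)=\min_{i\ge l}K_i(Q)$. Suppose that the numbers $d_Q\ge0$, $Q\in S^*$, satisfy
\[
t_l(Q):=d_Q\prod_{i=1}^n(K_i(Q)\wedge M_l(Q))^{\gamma_i}\le\psi_l(M_l(Q)),\qquad1\le l\le n,
\]
where $\|\psi_l\|_{\ell^{1/\Gamma_l}(\DD)}\le N$. Then $\sum_{Q\in S^*}d_QZ_1(Q)\lesssim N$.
\end{theorem}

\begin{proof}
We may assume $N=1$. To each $Q\in S^*$ assign the largest $l\ge2$ such that $M_l(Q)=M_l(\pi_{l-1}Q)$, or $l=1$ if there is none. Fix $l$ and consider only the cubes assigned to it. For $k\in\DD$ and $b\in\N$, let $\CC_{k,b}$ consist of those with
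\[
M_l(Q)=k,\qquad2^{-b}<t_l(Q)\le2^{1-b}.
\]
This family is empty unless $\psi_l(k)>2^{-b}$. It is contained in $\bigcup_{i\ge l}\{K_i\le k\}$, so it is $(H_l,Ck)$-Carleson by Lemmas~\ref{lem:life}(b) and~\ref{lem:transfer}.

On $\CC_{k,b}$ we have $1\ge t_n\ge(M_n/k)^{\gamma_n}t_l$. Hence
\begin{equation}\label{eq:window}
k\le M_i(Q)<k':=2^{\lceil b/\gamma_n\rceil+1}k,\qquad i\ge l.
\end{equation}

For $\kappa\in\DD$, the family $\GG_{\ge i}(\kappa)=\bigcup_{h\ge i}\GG_h(\kappa)$ is $(H_i,C)$-Carleson by Lemmas~\ref{lem:life}(c) and~\ref{lem:transfer}. Suppose that exactly one of $M_i(Q)$, $M_i(\pi_{i-1}Q)$ is at least $\kappa$. Then the same is true of $K_h(Q)$, $K_h(\pi_{i-1}Q)$ for some $h\ge i$, and so $\GG_{\ge i}(\kappa)$ contains a cube between $Q$ and $\pi_{i-1}Q$. This will provide the cubes $G_i(Q)$ in Lemma~\ref{lem:level}.

Let $\CC'_{k,b}$ consist of those $Q\in\CC_{k,b}$ for which $M_i(\pi_{i-1}Q)\notin[k,k')$ for every $i>l$, and let $\CC''_{k,b}$ be the rest.

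\smallskip
\emph{The families $\CC'_{k,b}$.} By~\eqref{eq:window}, Lemma~\ref{lem:level} applies with the families $\GG_{\ge i}(k)\cup\GG_{\ge i}(k')$ and $L\approx1$. Writing $\mm_i(k)=\mm_i(\bigcup_b\CC_{k,b})$, we get
\[
\sum_{Q\in\CC'_{k,b}}d_QZ_1(Q)\lesssim2^{-b}\prod_{i<l}\mm_i(k)^{\gamma_i}.
\]
If $i<l$, then $\pi_iQ$ determines $\pi_{l-1}Q$, and hence determines $k=M_l(\pi_{l-1}Q)$. Therefore $\sum_k\mm_i(k)\le1$. Sum over the $b$ with $2^{-b}<\psi_l(k)$, and then over $k$. By H\"older's inequality, the total is at most
\[
C\sum_k\psi_l(k)\prod_{i<l}\mm_i(k)^{\gamma_i}\le C.
\]

\smallskip
\emph{The families $\CC''_{k,b}$.} These occur only if $l<n$. By the choice of $l$, $M_i(Q)\ne M_i(\pi_{i-1}Q)$ for all $i>l$. These two numbers are separated by the level $\kappa=M_i(Q)$ or by $\kappa=2M_i(Q)$. So Lemma~\ref{lem:level} applies with the families $\bigcup_{k\le\kappa\le k'}\GG_{\ge i}(\kappa)$ and $L\approx b$. It gives
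\[
\sum_{Q\in\CC''_{k,b}}d_QZ_1(Q)\lesssim2^{-b}b^n\prod_{i\le l}\mm_i(\CC''_{k,b})^{\gamma_i}.
\]
Fix $b$ and $i\le l$. The cube $\pi_iQ$ determines the numbers $M_h(\pi_{h-1}Q)$, $h>l$, and one of them lies in $[k,k')$. This leaves at most $Cb$ possible values of $k$. Thus $\sum_k\mm_i(\CC''_{k,b})\lesssim b$. Moreover, at most $2^{b/\Gamma_l}$ values of $k$ satisfy $\psi_l(k)>2^{-b}$. By H\"older's inequality, the sum over $k$ is at most
\[
C2^{-b}b^{n+1}\,2^{b\Gamma_{l+1}/\Gamma_l}=Cb^{n+1}2^{-b\gamma_l/\Gamma_l},
\]
which is summable in $b$.
\end{proof}

\section{Proof of Theorems~\ref{thm:strong} and~\ref{thm:weak}}\label{sec:multi}

When $p>1$, Lemma~\ref{lem:Ap} allows us to ignore the lifetime of the weight with the smallest stopping cube. This is the source of the index $j$ in~\eqref{eq:theta}.

\begin{proposition}\label{prop:core}
Let $p>1$ and $n=m+1$. Relabel the indices $0,\dots,m$ as $1,\dots,n$ in any order, and take $\gamma_i=\beta_i$. If~\eqref{eq:aTheta} and~\eqref{eq:data} hold, then
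\[
\sum_{Q\in S^*}a_QZ_1(Q)\lesssim N:=\max\{N_{I,1}:n\in I\subset\{2,\dots,n\}\}.
\]
\end{proposition}

\begin{proof}
Let $\kappa_1=1$ and $\kappa_i=K_i\wedge K_n$ for $i\ge2$. Put $\Theta_Q=\Theta(\vec\kappa(Q))\ge a_Q$. Let $\PP$ consist of the cubes of $S^*$ that belong to $\FF_1$ or at which $\vec\kappa$ differs from its value at the parent. Given $Q\in S^*$, the smallest $P\in\PP$ containing $Q$ lies in the same $1$-block and has $\Theta_P=\Theta_Q$. By Lemma~\ref{lem:Ap},
\[
\sum_{Q\in S^*}a_QZ_1(Q)\lesssim\sum_{P\in\PP}\Theta_PZ_1(P).
\]

For a subfamily $\PP'\subset\PP$ and a set $J$ with $n\in J\subset\{2,\dots,n\}$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_{\PP'}\Theta_PZ_1(P)\le
\Big(\sum_{\PP'}\prod_{i\notin J}x_i^{\frac{\beta_i}{1-\beta_J}}\Big)^{1-\beta_J}
\Big(\sum_{\PP'}\Theta_P^{\frac1{\beta_J}}\prod_{i\in J}x_i^{\frac{\beta_i}{\beta_J}}\Big)^{\beta_J}.
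\end{equation}
We apply Theorem~\ref{thm:embed} to the indices in $J$. It shows that the second factor is at most $C\max_I\|\varphi_I\|_{\ell^{1/\beta_I}(\DD)}$, provided that for each non-empty final segment $I$ of $J$ and each $P\in\PP'$,
\begin{equation}\label{eq:check}
\Theta_P\prod_{i\in J}(K_i(P)\wedge M)^{\beta_i}\le\varphi_I(M),\qquad M=\min_{i\in I}K_i(P).
\end{equation}
Note that $M\le K_n(P)$, so $K_i\wedge M\le\kappa_i$ for $i\ge2$. Every cube of $\PP$ falls under one of three cases.

\smallskip
\emph{Case 1: $P\in\FF_1$.} Take $J=\{2,\dots,n\}$. The first factor in~\eqref{eq:holder} is at most $1$. By the monotonicity of $\Theta$, \eqref{eq:check} holds with $\varphi_I=\theta_{I,1}$. These cubes contribute at most $CN$.

\smallskip
\emph{Case 2: $K_n(P)=k\ne K_n(\widehat P)$.} For fixed $k$ these cubes lie in $\GG_n(k)\cup\GG_n(2k)$, and
\[
\Theta_P\le\Theta(1,\dots,1,k)\le k^{-\beta_n}\theta_{\{n\},1}(k)\le k^{-\beta_n}N.
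\]
By Lemma~\ref{lem:life}(c) and~\eqref{eq:outer}, they contribute at most $Ck^{-\beta_n}N$. This is summable over $k\in\DD$.

\smallskip
\emph{Case 3: $K_n(P)=K_n(\widehat P)$, and $\kappa_h(P)=k\ne\kappa_h(\widehat P)$ for some $1<h<n$.} Fix $h$ and $k$. If $\kappa_h(\widehat P)<k$, then $K_h(\widehat P)<k\le K_h(P)$. If $\kappa_h(\widehat P)>k$, then $K_h(P)=k<K_h(\widehat P)$. Thus $P\in\GG_h(k)\cup\GG_h(2k)$.

Take $J=\{2,\dots,n\}\setminus\{h\}$. The first factor in~\eqref{eq:holder} is bounded, by~\eqref{eq:outer} applied to the two indices $1$ and $h$.

To check~\eqref{eq:check}, consider the vector with entry $1$ in position $1$, entry $k$ in position $h$, and entries $K_i(P)\wedge M$ elsewhere. It is at most $\vec\kappa(P)$ in each coordinate. If $M\ge k$, it is admissible in the definition of $\theta_{I,1}(M)$. If $M<k$, raise its last entry from $M$ to $k\le K_n(P)$. The new vector is still at most $\vec\kappa(P)$, and it is admissible for $\theta_{\{n\},1}(k)\le N$. Hence~\eqref{eq:check} holds with
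\[
\varphi_I(M)=k^{-\beta_h}
\begin{cases}
\theta_{I,1}(M),&M\ge k,\\
(M/k)^{\beta_n}N,&M<k.
\end{cases}
\]
These cubes contribute at most $Ck^{-\beta_h}N$. It remains to sum over $k\in\DD$ and $h$.
\end{proof}

The data~\eqref{eq:data} will come from principal cubes. Given $f_i\ge0$ in $L^{p_i}(\s_i)$, we first discard the cubes with $\int_Qf_i\s_i\,d\mu=0$ for some $i$, and compute lifetimes in the remaining family. Let $\FF_i$ contain the maximal cubes of $S$ and, with each of its members $F$, the maximal cubes of $S$ inside $F$ on which the $\s_i$-average of $f_i$ is more than twice that on $F$. Let $\alpha_i(Q)$ be the $\s_i$-average of $f_i$ on $\pi_iQ$, and put
\[
x_i(Q)=\alpha_i(Q)^{p_i}\s_i(Q).
\]
Then $\av{f_i\s_i}_Q\le2\alpha_i(Q)\av{\s_i}_Q$, and $\FF_i$ is $(\s_i,2)$-Carleson. By the dyadic Carleson embedding theorem, $\sum_{F\in\FF_i}x_i(F)\lesssim\|f_i\|_{L^{p_i}(\s_i)}^{p_i}$. So~\eqref{eq:data} holds once the norm of $f_i$ is normalized to be a small constant.

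\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $p>1$ and take $f_0\ge0$ in $L^{p'}(u)$, normalized in the same way. Since $\mu(Q)\prod_{i=0}^m\av{\s_i}_Q=a_Q\prod_{i=0}^m\s_i(Q)^{\beta_i}$,
\begin{equation}\label{eq:form}
\int T^S(f_1\s_1,\dots,f_m\s_m)f_0u\,d\mu\lesssim\sum_{Q\in S}a_Q\prod_{i=0}^mx_i(Q)^{\beta_i}.
\end{equation}
Proposition~\ref{prop:core}, applied to each ordering of the indices, bounds this by $CN(\A)$. The theorem follows by duality.

If $p\le1$, then
\[
\|T^S(f_1\s_1,\dots,f_m\s_m)\|_{L^p(u)}^p\le\sum_{Q\in S}u(Q)\prod_{i=1}^m\av{f_i\s_i}_Q^p\lesssim\sum_{Q\in S}a_Q^p\prod_{i=1}^mx_i(Q)^{p\beta_i}.
\]
For each ordering of $1,\dots,m$, apply Theorem~\ref{thm:embed} with $n=m$, $\gamma_i=p\beta_i$ and $d_Q=a_Q^p$. By~\eqref{eq:aTheta}, its hypothesis holds with $\psi_l=\theta_{I,0}^p$, where $I=\{l,\dots,m\}$. The norm of this sequence in $\ell^{1/\Gamma_l}(\DD)$ is $N_{I,0}^p$.
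\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Put $\tau_Q=\prod_{i=1}^m\av{f_i\s_i}_Q$, $U=\sum_Q\tau_Q\chi_Q$ and $U_R=\sum_{Q\subset R}\tau_Q\chi_Q$ for $R\in S$. Apply~\eqref{eq:form} to the family $\{Q\in S:Q\subset R\}$, with $f_0$ a multiple of $\chi_R$. Then $\FF_0=\{R\}$, so we need only the orderings in which the index $0$ comes last. Proposition~\ref{prop:core} gives
\begin{equation}\label{eq:testing}
\int_RU_R\,u\,d\mu\lesssim W(\A)\,u(R)^{1/p'}\prod_{i=1}^m\|f_i\chi_R\|_{L^{p_i}(\s_i)}.
\end{equation}

Given $\lambda>0$, let $R$ run over the maximal cubes of $S$ with $\sum_{Q\supset R}\tau_Q>\lambda$. They partition $\{U>\lambda\}$, and $U\le\lambda+U_R$ on $R$. By~\eqref{eq:testing} and the inequalities of Chebyshev and Young,
\[
u(R\cap\{U>2\lambda\})\le2^{-p-1}u(R)+C\lambda^{-p}W(\A)^p\prod_{i=1}^m\|f_i\chi_R\|_{L^{p_i}(\s_i)}^p.
\]
Sum over $R$ using H\"older's inequality, multiply by $(2\lambda)^p$, and take the supremum over $\lambda$. We obtain
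\[
\|U\|_{L^{p,\infty}(u)}^p\le\tfrac12\|U\|_{L^{p,\infty}(u)}^p+CW(\A)^p\prod_{i=1}^m\|f_i\|_{L^{p_i}(\s_i)}^p.
\]
The left side is finite because $S$ is finite, and the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:lorentz}}\label{sec:lorentz}

We argue by duality. Let $f_1\in L^{p,r}(\s)$ and $f_0\in L^{p',s'}(u)$ be non-negative, with norms equal to a small constant. Since $r\le p$ and $s'\le p'$, their norms in $L^p(\s)$ and $L^{p'}(u)$ are also small. So~\eqref{eq:data} holds for their principal cubes. By~\eqref{eq:form}, we must bound the sum of
\[
\lambda_Q=a_Q\,x_0(Q)^{1/p'}x_1(Q)^{1/p}=\tau_Q\,\alpha_0(Q)\,u(Q),\qquad\text{where now }\tau_Q=\alpha_1(Q)\av{\s}_Q.
\]
The problem is symmetric under the exchange of $(u,f_0,p',s')$ and $(\s,f_1,p,r)$. It is therefore enough to show that
\begin{equation}\label{eq:half}
\sum_{Q\in S^*}\lambda_Q\lesssim\|\epsilon\|_{\ell^s},\qquad S^*=\{Q:\pi_0Q\subset\pi_1Q\},\quad\epsilon(k)=\Theta(1,k).
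\end{equation}
Let $K$ be the lifetime of $\s$ if $s<\infty$, and let $K\equiv1$ if $s=\infty$. In both cases $a_Q\le\epsilon(K(Q))$. In this section a block is a set $\{Q\in S^*:\pi_0Q=F\}$.

\smallskip
Consider first the cubes with $K(Q)=k\ne K(\pi_0Q)$. These occur only if $s<\infty$. Each of them lies inside a cube of $\GG_1(k)\cup\GG_1(2k)$ from the same block. By Lemma~\ref{lem:Ap}, Lemma~\ref{lem:life}(c) and~\eqref{eq:outer}, they contribute at most $C\epsilon(k)\le Ck^{-1/s}\|\epsilon\|_{\ell^s}$. This is summable over $k\in\DD$.

\smallskip
Now fix an integer $b\ge0$ and consider the cubes with
\[
K(Q)=K(\pi_0Q),\qquad2^{-b-1}\epsilon(K(Q))<a_Q\le2^{-b}\epsilon(K(Q)).
\]
Let $\PP$ consist of the maximal such cubes in each block. Within a block, $a_Q$ varies on these cubes by a factor less than $2$. So by Lemma~\ref{lem:Ap} their contribution is at most $C\sum_{P\in\PP}\lambda_P$.

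The family $\PP$ is $(u,3)$-Carleson. Indeed, its cubes $P\subset R$ with $\pi_0P\subset R$ have total mass at most $2u(R)$, since $\FF_0$ is $(u,2)$-Carleson, and the remaining cubes $P\subset R$ are disjoint. Put $U=\sup_{P\in\PP}\tau_P\chi_P$, and let $M_u$ be the dyadic maximal operator with respect to $u\,d\mu$. By interpolation, $M_u$ is bounded on $L^{p',s'}(u)$ uniformly in $u$. The layer cake formula and H\"older's inequality in Lorentz spaces give
\[
\sum_{P\in\PP}\lambda_P\le3\int\sup_{P\in\PP}\big(\tau_P\alpha_0(P)\chi_P\big)u\,d\mu\le3\int U\,M_uf_0\,u\,d\mu\lesssim\|U\|_{L^{p,s}(u)}.
\]

For $h\in\mathbb Z$, let $\PP_h=\{P\in\PP:2^h<\tau_P\le2^{h+1}\}$. On the cubes of $\PP_h$ with $\pi_1P=F$, the averages $\av{\s}_P$ agree up to a factor $2$. Since $S$ is $(\mu,2)$-Carleson, their $\s$-measures add up to at most $4\s(F)$. Hence
\begin{equation}\label{eq:height}
\sum_{P\in\PP_h}x_1(P)\le4.
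\end{equation}
Because $\tau_P^pu(P)=a_P^px_1(P)$, we also have
\[
v_h:=2^{hp}u(\{2^h<U\le2^{h+1}\})\le\sum_{P\in\PP_h}a_P^px_1(P).
\]
Recall that $\|U\|_{L^{p,s}(u)}\approx\|(v_h^{1/p})_h\|_{\ell^s(\mathbb Z)}$. If $s=\infty$, \eqref{eq:height} shows that this is at most $C2^{-b}\epsilon(1)$. If $s<\infty$, we use H\"older's inequality with~\eqref{eq:height}, and then Lemma~\ref{lem:life}(b) with~\eqref{eq:data}:
\[
\sum_hv_h^{s/p}\lesssim\sum_{P\in\PP}a_P^sx_1(P)\le2^{-bs}\sum_{k\in\DD}6k\,\epsilon(k)^s\lesssim2^{-bs}\|\epsilon\|_{\ell^s}^s.
\]
In both cases $\|U\|_{L^{p,s}(u)}\lesssim2^{-b}\|\epsilon\|_{\ell^s}$. Summing over $b$ proves~\eqref{eq:half}. \qed

\section{Necessity of the conditions and examples}\label{sec:examples}

Up to a constant, the $m$-linear Riesz transform on $\R$ has kernel
\[
\frac{\sum_i(y_i-x)}{\big(\sum_i|y_i-x|^2\big)^{(m+1)/2}}.
\]
For $x<0<y_1,\dots,y_m$, this is at least $c(|x|+\sum y_i)^{-m}$. Put $J_t=[-2^t,2^t]$ for integers $t\ge0$. If the functions $g_i\ge0$ are supported in $(0,\infty)$, it follows that
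\begin{equation}\label{eq:lower}
T(g_1,\dots,g_m)(x)\gtrsim\sum_{t\ge0}2^{-mt}\chi_{J_t}(x)\prod_{i=1}^m\int_{J_t}g_i,\qquad x<0.
\end{equation}

Let $R_t^i=(2^{t-1},2^t]$ for $i\ge1$, and $R_t^0=[-2^t,-2^{t-1})$. Each weight $\s_i$ will be supported on finitely many of the intervals $R_t^i$, $t\ge0$. An interval that meets all the supports contains $[-1/2,1/2]$, so it lies in some $J_t$, $t\ge1$, of comparable length. By~\eqref{eq:cubeball}, it is enough to check the bump conditions on these $J_t$. We will do so with the following bound. If $0\le d\le k$, $k\in\N$ and $|E\cap J_t|\le2^{-d}|J_t|$, then
\begin{equation}\label{eq:indicator}
\|\chi_E\|_{\Phi,J_t}\le\frac1{\Phi^{-1}(2^d)}\le\frac{2^{-d}}{e_\Phi(k)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
\emph{The Lorentz inequality.} Fix $t_0\in\N$ and let
\[
\s=\chi_{R_0^1},\qquad u=\sum_{t=1}^{t_0}w_t\chi_{R_t^0},\qquad w_t^{1/p}=2^{t/p'}\Theta(1,t).
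\]
The sequence $w_t$ is non-decreasing, since each $2^te_\Phi(t)$ is increasing. By~\eqref{eq:indicator},
\[
\|u\|_{\Phi_0,J_t}\le w_t/e_{\Phi_0}(1),\qquad\|\s\|_{\Phi_1,J_t}\le2^{-t}/e_{\Phi_1}(t).
\]
Thus $[u,\s]_\A\lesssim1$. For $1\le t\le t_0$ we have $T\s\gtrsim2^{-t}$ on $R_t^0$, and $u(R_t^0)^{1/p}\approx2^t\Theta(1,t)$. Hence
\[
\|T\s\|_{L^{p,s}(u)}\gtrsim\|(\Theta(1,t))_{t\le t_0}\|_{\ell^s}.
\]
Let $t_0\to\infty$. The other term of $N^{r,s}(\A)$ is obtained in the same way from the dual inequality, since $T^*=-T$.

\smallskip
\emph{The multilinear inequalities: choice of scales.} Fix $I$ and $j$, with $j=0$ if $p\le1$, and write $\theta=\theta_{I,j}$. Let $I'$ be the set of indices outside $I\cup\{j\}$. Put $c_0=\min_i(1-\beta_i)>0$, and fix $L\in\DD$ with $L\ge1+4m/c_0$.

Let $\DD_0\subset\DD$ be finite, and suppose $\theta^*=\max_{\DD_0}\theta>0$. The $k\in\DD_0$ with $\theta(k)<\theta^*/k$ contribute at most $C(\theta^*)^{1/\beta_I}$ to $\sum_{\DD_0}\theta^{1/\beta_I}$. Discard them, and split the rest according to $\log_2k$ modulo $\log_2L$. We obtain a set $\DD_1\subset\DD_0$, whose elements have successive ratios at least $L$, such that
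\[
\Sigma:=\sum_{k\in\DD_1}\theta(k)^{1/\beta_I}\gtrsim\sum_{k\in\DD_0}\theta(k)^{1/\beta_I}.
\]
It suffices to show that $C_0\gtrsim\Sigma^{\beta_I}$. For $k\in\DD_1$, let $(k_0,\dots,k_m)$ attain the maximum in~\eqref{eq:theta}, and let $\Theta_k$ be the value of $\Theta$ there. Then
\begin{equation}\label{eq:Thetak}
k^{-m-1}\theta^*\le\Theta_k\le\theta^*.
\end{equation}

Let $U_k$ be the set of integers in $(k/2,k]$. For $t\in U_k$, put $d_j(t)=0$ and $d_i(t)=t$ for $i\in I$. For $i\in I'$, let $d_i(t)\in[0,Lk_i)$ be the remainder of $t-\min U_k$ modulo $Lk_i$. Call $t$ \emph{good} if $d_i(t)<k_i$ for all $i\in I'$. This requires at most $m\log_2L$ specified binary digits of $t-\min U_k$ to vanish. So $U_k$ has at least $L^{-m}k/2$ good elements. For $t\in U_k$, $k\in\DD_1$, define
\[
\ell(t)=\sum_{i\ne j}(1-\beta_i)(d_i(t)\wedge k_i),\qquad w_t^{1-\beta_j}=2^{\ell(t)}\Theta_k.
\]

We claim that
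\begin{equation}\label{eq:mono}
w_t\lesssim w_{t'}\quad\text{if $t\le t'$ and $t$ is good.}
\end{equation}
Suppose first that $t,t'\in U_k$, and let $i\in I'$. Either $d_i(t')\ge d_i(t)$, or $d_i$ vanishes somewhere in $(t,t']$, in which case $t'-t>(L-1)k_i$. In both cases
\[
d_i(t')\wedge k_i\ge d_i(t)-\frac{t'-t}{L-1}.
\]
As $I$ is non-empty, $\ell(t')-\ell(t)\ge(c_0-\frac m{L-1})(t'-t)\ge0$. Suppose next that $t\in U_k$ and $t'\in U_{k'}$ with $k'\ge Lk$. Then $\ell(t')-\ell(t)\ge c_0k'/2-mk\ge c_0k'/4$, while $\Theta_k/\Theta_{k'}\le(k')^{m+1}$ by~\eqref{eq:Thetak}. This proves~\eqref{eq:mono}.

\smallskip
\emph{The weights.} With $t$ running over $\bigcup_{k\in\DD_1}U_k$, put
\[
\s_i=\chi_{R_0^i}\ \ (i\in I),\qquad
\s_i=\sum_{d_i(t)=0}\chi_{R_t^i}\ \ (i\in I'),\qquad
\s_j=\sum_{t\text{ good}}w_t\chi_{R_t^j}.
\]
Let $t\in U_k$. For $i\ne j$, the support of $\s_i$ has density at most $2^{-d_i(t)}$ in $J_t$. By~\eqref{eq:mono}, $\s_j\lesssim w_t$ on $J_t$. So~\eqref{eq:indicator} gives, for every $\vec\Phi\in\A$,
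\[
\prod_{i=0}^m\|\s_i\|_{\Phi_i,J_t}^{1-\beta_i}\lesssim w_t^{1-\beta_j}2^{-\ell(t)}\prod_{i=0}^me_{\Phi_i}(k_i)^{-(1-\beta_i)}\le1.
\]
If $t\ge1$ belongs to no $U_k$, all the weights vanish on $J_t\setminus J_{t-1}$, and the norms on $J_t$ are at most those on $J_{t-1}$. Also $\s_j=0$ on $J_0$. Thus $[\vec\s]_\A\lesssim1$.

\smallskip
\emph{The functions.} Let $y_k=\theta(k)^{1/\beta_I}/\Sigma$. For $i\in I$, take $f_i=\chi_{R_0^i}$. For $i\notin I$, let $f_i$ vanish off the support of $\s_i$ and be constant on each interval $R_t^i$ of that support, with
\[
\int_{R_t^i}f_i^{p_i}\s_i=y_kk_i/k\qquad(t\in U_k).
\]
We do not define $f_0$ if $p\le1$. For each $k$ there are at most $k/k_i$ such intervals, so $\|f_i\|_{L^{p_i}(\s_i)}\le1$.

Let $t\in U_k$ be good and put $R^i=R^i_{t-d_i(t)}\subset J_t$. Then
\[
\prod_{i=0}^m\s_i(R^i)^{1-\beta_i}\approx2^{mt-\ell(t)}w_t^{1-\beta_j}=2^{mt}\Theta_k.
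\]
Moreover, $\int_{R^i}f_i\s_i$ is comparable to $\s_i(R^i)^{1-\beta_i}$ for $i\in I$, and equals $(y_kk_i/k)^{\beta_i}\s_i(R^i)^{1-\beta_i}$ for $i\notin I$.

If $p>1$, summing~\eqref{eq:lower} over the good $t$ gives
\begin{align*}
\int T(f_1\s_1,\dots,f_m\s_m)f_0u
&\gtrsim\sum_{k\in\DD_1}k\,\Theta_k\prod_{i\notin I}\Big(\frac{y_kk_i}k\Big)^{\beta_i}\\
&=\sum_{k\in\DD_1}\theta(k)y_k^{1-\beta_I}=\Sigma^{\beta_I}.
\end{align*}
This is the required bound for the strong type inequality. If $0\in I$, then $f_0=u=\chi_{R_0^0}$, and the left side is also controlled by the $L^{p,\infty}(u)$ norm. This settles the weak type inequality.

If $p\le1$, we instead integrate over the disjoint intervals $R_t^0$, $t$ good:
\begin{align*}
\int|T(f_1\s_1,\dots,f_m\s_m)|^pu
&\gtrsim\sum_{k\in\DD_1}k\,\Theta_k^p\prod_{i\in I'}\Big(\frac{y_kk_i}k\Big)^{p\beta_i}\\
&=\sum_{k\in\DD_1}\theta(k)^py_k^{1-p\beta_I}=\Sigma^{p\beta_I}.
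\end{align*}

\smallskip
\emph{A single tuple.} Suppose that $\A$ is finite and the relevant quantity is infinite. We have constructed a sequence of tuples of bounded, compactly supported weights, with bounded bump constants and operator norms tending to infinity. Translate them successively to the right and add them. The Orlicz norm of a bounded function of compact support tends to $0$ as the length of the interval grows. So we can place each tuple so far from its predecessors that every interval which meets it and a predecessor, but no later tuple, has all the relevant norms at most $1$. The sum has the required properties.
\end{proof}

\begin{remark}
The restriction $r\le p\le s$ in Theorem~\ref{thm:lorentz} is necessary for every finite system. Take $\nu$ widely separated pairs of adjacent intervals. Let both intervals of the $i$-th pair have length $v_i^{1/p}z_i^{1/p'}$. Spread $u$-mass $v_i$ uniformly on one of them and $\s$-mass $z_i$ on the other. The bump constant is bounded independently of $\nu$. If $f=z_i^{-1/p}$ on the $i$-th pair, then the Hilbert transform of $f\s$ has modulus at least $cv_i^{-1/p}$ on the corresponding part of the support of $u$. The choice $z_i=1$, $v_i=2^i$ forces $\nu^{1/s}\le C\nu^{1/p}$. The choice $z_i=2^i$, $v_i=1$ forces $\nu^{1/p}\le C\nu^{1/r}$.
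\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Here constants may depend on $\Lambda$. We have
\[
\Theta(k_0,\dots,k_m)\approx\min_{\lambda\in\Lambda}\prod_ik_i^{-(1-\beta_i)\lambda_i},
\]
and the minimum does not change if $\Lambda$ is replaced by its convex hull. Fix $j$ and put $v(\lambda)=((1-\beta_i)\lambda_i-\beta_i)_{i\ne j}$. The stated condition says that the convex hull of $v(\Lambda)$ meets the open positive orthant. If it does, then $\theta_{I,j}(k)\lesssim k^{-c}$ for some $c>0$ and all $I$.

If it does not, the separation theorem gives numbers $\xi_i\ge0$, $i\ne j$, with $\max\xi_i=1$ and $\xi\cdot v(\lambda)\le0$ for all $\lambda\in\Lambda$. Take $I=\{i:\xi_i=1\}$, and let $k_i$ be the largest element of $\DD$ not exceeding $k^{\xi_i}$. Then $\theta_{I,j}(k)\gtrsim1$ for all $k$, so $N_{I,j}=\infty$.
\end{proof}

\begin{remark}\label{rem:example}
Let $m=2$ and $p_1=p_2=2$, so that $p=1$. Consider $\A=\{(t,\Phi_1,t),(t,t,\Phi_2)\}$, where for large $t$ and some $\delta>0$,
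\[
\Phi_1(t)\approx t(\log t)^{3/2}(\log\log t)^\delta,\qquad\Phi_2(t)\approx t(\log t)^3.
\]
Then
\[
\Theta(1,k_1,k_2)\approx\min\big(k_1^{-3/4}\log(2k_1)^{-\delta/2},\,k_2^{-3/2}\big).
\]
If $2\in I$, then $\theta_{I,0}(k)\lesssim k^{-1/2}$. For $I=\{1\}$, the maximum in~\eqref{eq:theta} is reached, up to a constant, at $k_2\approx k^{1/2}\log(2k)^{\delta/3}$. This gives $\theta_{\{1\},0}(k)\approx\log(2k)^{-\delta/3}$. So this system implies the strong type inequality exactly when $\delta>3/2$.

By contrast, bumping $\s_1$ and $\s_2$ together with Young functions satisfying the usual $B_2$ hypothesis gives a profile $\epsilon_1(k_1)\epsilon_2(k_2)$, with $\epsilon_i\in\ell^2$ non-increasing. Suppose such a product majorizes $\Theta(1,k_1,k_2)$. The Cauchy-Schwarz inequality along the curve above then gives $\sum_{k\in\DD}\log(2k)^{-\delta/3}<\infty$, that is, $\delta>3$. The range $3/2<\delta\le3$ is therefore covered by Theorem~\ref{thm:strong}, but not by comparison with any such product.
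\end{remark}

\end{document}
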